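\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bE}{\mathbf{E}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\polyloglog}{polyloglog}
\DeclareMathOperator{\Inc}{Inc}

\begin{document}

\begin{abstract}
We settle the deterministic complexity of approximate maximum-weight matching in the LOCAL model, as a function of the degree $\Delta$, for hypergraphs of rank $r \geq 3$. Harris (2019) found a matching within a factor $O(r)$ of the fractional optimum in $\tilde O(r \log \Delta + \log^2 \Delta + \log^* n)$ rounds. We show that $O(\log^2(r\Delta) + \log^* n)$ rounds suffice and, as our main result, that $o(\log^2 (r\Delta)) + O(\log^* n)$ rounds do not. The previous lower bound was $\Omega(\log \Delta / \log\log \Delta)$. We also determine the trade-off between time and approximation ratio, and we show that $\Omega(\log^2 \Delta)$ rounds are needed to find an independent set containing an $\Omega(1/\Delta)$ fraction of the vertices of a graph.

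For graph matching, we prove that any constant approximation ratio needs $\Omega(\log^{3/2} \Delta / (\log\log \Delta)^3)$ deterministic rounds. Up to $\polyloglog \Delta$ factors, this matches a recent algorithm of Ghaffari \& Grunau (2026). Thus the optimal exponent of $\log \Delta$ is $3/2$ for graphs and $2$ for every higher rank. The proofs apply round elimination to a linear programming certificate for the approximation guarantee.
\end{abstract}

\title[Tight bounds for local approximation of matchings]{Tight bounds for deterministic local approximation of maximum matching in graphs and hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}
Let $H = (V,E)$ be a hypergraph whose edges have size at most $r$ (the rank) and whose vertices have degree at most $\Delta$. Given weights $a : E \to [0,\infty)$, the \emph{Hypergraph Maximum Weight Matching (HMWM)} problem asks for a set $M$ of disjoint edges with the largest total weight $a(M)$. We study deterministic approximation algorithms for it in Linial's LOCAL model \cite{lin92}, in the regime where the network size $n$ contributes only $O(\log^* n)$ rounds.

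Harris \cite{harris} gave an $O(r)$-approximation in $\tilde O(r \log \Delta + \log^2 \Delta + \log^* n)$ rounds. Faour, Ghaffari, Grunau, Kuhn and Rozho\v{n} \cite{fggkr} later obtained $O(\log^2(r \Delta W) + \log^* n)$ rounds for integer weights up to $W$. Both algorithms round a fractional solution in about $\log \Delta$ stages, and spend about $\log \Delta$ rounds on each stage to keep its relative error below $1/\log \Delta$. The best lower bound has been the $\Omega(\log \Delta / \log\log \Delta)$ of Kuhn, Moscibroda and Wattenhofer \cite{kmw}, which randomized algorithms nearly attain \cite{harris}. It has been open whether deterministic algorithms can avoid the second factor of $\log \Delta$. We show that they cannot.

\begin{theorem}[Simplified]
\label{main1}
A deterministic algorithm finds a $16r$-approximation to HMWM in $O(\log^2 (r \Delta) + \log^* n)$ rounds. For every fixed $r \geq 3$, no deterministic algorithm finds a constant-factor approximation in $o(\log^2 \Delta) + O(\log^* n)$ rounds, even with unit weights.
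\end{theorem}

The $\log^* n$ term is known to be necessary as well \cite{chw, lw, harris}.

The full version of Harris's theorem compares $a(M)$ with the maximum weight $a^*(H)$ of a fractional matching. For this guarantee we also find the correct dependence on the rank and on the approximation ratio. Here and below, we say that a problem \emph{needs $T$ rounds} if no deterministic algorithm solves it in fewer rounds for any $n \geq n_0$, where $n_0$ is a threshold with $\log^* n_0 \leq \log^*(r \Delta) + O(1)$.

\begin{theorem}
\label{main2}
Consider the problem of finding a matching $M$ with $a(M) \geq \frac{a^*(H)}{\rho r}$, where $\Delta \geq 2$.
\begin{enumerate}
\item For $r \geq 2$ and $16 \leq \rho \leq 16 r \Delta$, it has a deterministic algorithm with round complexity
$$
O \Bigl( \frac{\log^2 (r \Delta)}{\log \rho} + \log(r\Delta) \log^*(r \Delta) + \log^* n \Bigr).
$$
\item For $r \geq 3$ and $2 \leq \rho \leq (r\Delta)^{c}$, where $c > 0$ is an absolute constant, it needs $\Omega \bigl( \frac{\log^2 (r \Delta)}{\log \rho} \bigr)$ rounds, even with unit weights.
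\end{enumerate}
\end{theorem}

Part (1) is a short adaptation of the rounding method of \cite{fggkr}. The main contribution is part (2).

\subsection{Graph matching}
The hypothesis $r \geq 3$ cannot be dropped. For graphs, Ghaffari and Grunau \cite{gg26} recently improved Fischer's $O(\log^2 \Delta + \log^* n)$ bound \cite{fischer} to
$$
O \bigl( \log^{3/2} \Delta \, (\log\log \Delta)^2 + \sqrt{\log \Delta} \, \log^* n \bigr)
$$
rounds, for a $(1+\epsilon)$-approximate maximum cardinality matching with $\epsilon$ fixed. We prove that the exponent $3/2$ is optimal.

\begin{theorem}
\label{main3}
The following hold for maximum cardinality matching in graphs of sufficiently large degree $\Delta$. The hard instances are regular and bipartite, and the bipartition may be given.
\begin{enumerate}
\item For every fixed $\rho \geq 1$, a $\rho$-approximation needs $\Omega \bigl( \frac{\log^{3/2} \Delta}{(\log\log \Delta)^3} \bigr)$ rounds.
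\item For $\Delta^{-c} \leq \epsilon \leq 1/4$, where $c > 0$ is an absolute constant, a $(1+\epsilon)$-approximation needs $\Omega \bigl( \frac{\log^{3/2} \Delta}{\epsilon \log^3 (\epsilon^{-1} \log \Delta)} \bigr)$ rounds.
\end{enumerate}
\end{theorem}

Table~\ref{tab1} lists the bounds for fixed rank and constant approximation ratio.

\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|l|}
\hline
Ref & Rank & Type & Rounds \\
\hline \hline
\cite{fischer} & $2$ & Upper bound & $\log^2 \Delta$ \\ \hline
\cite{gg26} & $2$ & Upper bound & $\log^{3/2} \Delta \, (\log\log \Delta)^2$ \\ \hline
\cite{harris} & $\geq 2$ & Upper bound & $\log^2 \Delta \polyloglog \Delta$ \\ \hline
\cite{fggkr} & $\geq 2$ & Upper bound & $\log^2 (\Delta W)$ \\ \hline
\cite{kmw} & $\geq 2$ & Lower bound & $\log \Delta / \log\log \Delta$ \\
\hline \hline
This paper & $\geq 2$ & Upper bound & $\log^2 \Delta$ \\ \hline
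This paper & $\geq 3$ & Lower bound & $\log^2 \Delta$ \\ \hline
This paper & $2$ & Lower bound & $\log^{3/2} \Delta / (\log\log \Delta)^3$ \\ \hline
\end{tabular}
\vspace{1mm}
\caption{Deterministic constant-factor approximation of matchings. Terms involving $\log^* n$ are omitted.}
\label{tab1}
\end{table}

\subsection{Independent sets and local rounding}
A basic application of local rounding is to find an independent set of size $\Omega(|V|/\Delta)$ in a graph. This takes $O(1)$ rounds with randomness (in expectation), and $O(\log^2 \Delta + \log^* n)$ rounds without it \cite{fggkr}. The latter bound is optimal, so the general rounding theorem of \cite{fggkr} cannot be sped up.

\begin{corollary}
\label{cor-is}
For every fixed $\rho$, finding an independent set of size at least $\frac{|V|}{\rho \Delta}$ in graphs of maximum degree $\Delta$ needs $\Omega(\log^2 \Delta)$ rounds.
\end{corollary}

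\subsection{Overview and outline}
Round elimination applies to problems whose solutions can be checked locally, whereas the size of a matching is a global quantity. In Section~\ref{cert-sec}, we bridge this gap by linear programming duality. If an algorithm matches a $\gamma$ fraction of the vertices of every regular instance, then this fact has a local proof by discharging.

In Section~\ref{elim-sec}, we turn that proof into a system of monotone functions $g_i(y_i)$, one for each edge and each of its endpoints. We call the argument $y_i$ a \emph{price}. The functions at a vertex have a bounded sum, and this property survives when we remove one layer of the algorithm's view by taking pointwise maxima and minima. We also want to keep the following condition at each edge: $\sum_i g_i(y_i)$ is non-negative unless $\sum_i y_i$ is at most the logarithm of the total height of the functions. When no layers are left, some edge has height about $1/\Delta$. So the condition then applies to prices which are lower, by $\Omega(\log \Delta)$, than at the start.

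Maxima and minima do not preserve the edge condition by themselves. We have to smooth the functions between steps, by adding a small random amount to each price. In Section~\ref{rank3-sec}, we show that in rank three this can be done without any loss: two of the prices move in opposite directions while the third stays fixed. After $t$ rounds the prices have spread by $O(\sqrt t)$. This has to be comparable to $\log \Delta$, so $t = \Omega(\log^2 \Delta)$.

In Section~\ref{rank-sec}, we give the algorithm and extend the lower bound to arbitrary rank.

In Sections~\ref{graph-sec} and \ref{step-sec}, we treat graphs. Here there is no third price, and smoothing does cause a loss. Using a heavy-tailed random step with variance about $N$, we reduce the loss to about $1/N$ per round. Ignoring logarithms, this gives $\log \Delta \lesssim t/N + \sqrt{tN}$, and the choice $N = t^{1/3}$ yields the exponent $3/2$.

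\subsection{Comparison with related work}
Round elimination was developed in \cite{bfh, brandt}. It gives strong lower bounds for \emph{maximal} matching \cite{bbhors, ks}, and recently an $\Omega(\log \Delta / \log\log \Delta)$ bound for $O(\Delta)$-coloring \cite{coloring}. These results do not apply to approximate matching. The bound of \cite{kmw} does apply, but it comes from the difficulty of finding a fractional matching. Our instances are regular, so the fractional problem is trivial on them and the whole cost lies in rounding.

Several tools in Section~\ref{cert-sec} are standard. We restrict the identifiers by an ID graph as in \cite{idgraph}, built by the deletion method of Erd\H{o}s \cite{erdos59}. Ramsey arguments for removing identifiers appear in \cite{ns, chw, ghs}; we use the partite theorem of Erd\H{o}s \cite{erdos64}, which keeps $\log^* n$ small. The realization of consistent tree statistics by a finite graph is familiar from the theory of graph limits \cite{el}. To our knowledge, the price systems and their smoothing are new.

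We note three limits of our results. For graphs, a factor $(\log\log \Delta)^5$ remains between Theorem~\ref{main3} and \cite{gg26}. For growing $r$, our tight lower bound concerns the comparison with $a^*(H)$, and we do not prove it for the weaker comparison with the integral optimum. Finally, the threshold $n_0$ is very large, so we obtain no useful bound in terms of $n$ alone. In that regime, graphs have deterministic algorithms taking $O(\log n)$ rounds for approximate matching \cite{bb26} and $\tilde O(\log n)$ rounds for maximal matching \cite{bls26}.

\subsection{Notation and conventions}
A \emph{fractional matching} is a map $h : E \to [0,1]$ whose values sum to at most $1$ at each vertex, and $a^*(H)$ is the maximum of $\sum_e a(e) h(e)$ over such maps. We write $[[\mathcal P]]$ for the indicator of a statement $\mathcal P$, and $z_+ = \max(z,0)$. The notation $\tilde O(z)$ means $z \polylog z$. Throughout, $\ell = \ln \Delta$.

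A \emph{regular $k$-partite hypergraph} has its vertices divided into \emph{sides} $V_1, \dots, V_k$, so that each edge has one vertex on each side and each vertex has degree exactly $\Delta$. The \emph{density} of a matching $M$ in a finite such hypergraph is $|M| / |V_1| = \Delta |M| / |E|$. For $k = 2$ there is a matching of density $1$. For $k = 3$ every maximal matching has density at least $1/3$, since an edge meets at most $3 \Delta$ edges.

\subsection{The LOCAL model}
We use the model of \cite{harris}. The network is the incidence graph $\Inc(H)$, whose \emph{nodes} are the vertices and edges of $H$. Adjacent nodes exchange messages of unlimited size in synchronous rounds. All nodes know the upper bounds $r$ and $\Delta$, and an upper bound $n$ on the number of nodes. They have distinct identifiers of $O(\log n)$ bits; our lower bounds use only the identifiers $1, \dots, n$. A \emph{matching algorithm} must output a matching on every input obeying these bounds. In the lower bounds, it may also be told the side of each vertex.

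An algorithm has \emph{depth} $t$ if the decision of each edge is a function of the ball of radius $2t+1$ around it in $\Inc(H)$, including the identifiers. A $T$-round algorithm has depth $T+1$. This holds both in the model above and, when $r = 2$, in the usual model on the graph itself.

\section{From algorithms to certificates}
\label{cert-sec}
In this section and the next, we fix $k \in \{2,3\}$, a degree $\Delta \geq 2$ and a depth $t \geq 1$.

We first replace identifiers by labels from a fixed $k$-partite hypergraph $X$ with sides $X_1, \dots, X_k$. Each vertex $\alpha$ of $X$ has $\Delta$ \emph{slots} $(\alpha,1), \dots, (\alpha, \Delta)$, and each edge of $X$ \emph{uses} one slot at each of its vertices. A slot may be used by many edges. The following routine lemma is proved in Appendix~\ref{id-app}.

\begin{lemma}
\label{id-lem}
There is such a hypergraph $X$, with $\Delta^{O(t)}$ vertices and edges, satisfying the following:
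\begin{enumerate}
\item[(X1)] $\Inc(X)$ has no cycle of length at most $4t+4$.
\item[(X2)] Every slot is used by some edge.
\item[(X3)] If we mark at least $|X_i|/2$ slots on each side $i$, then some edge uses only marked slots.
\end{enumerate}
\end{lemma}

A \emph{labeling} of a regular $k$-partite hypergraph maps its vertices and edges to those of $X$, preserving sides and incidences, so that the $\Delta$ edges at any vertex use the $\Delta$ different slots of its label. A labeling is injective on the neighbors of each node. By (X1), each ball of radius $2t+2$ in the incidence graph therefore has distinct labels, and it is a tree.

Let $e$ be an edge of a labeled hypergraph. Its \emph{branch on side $i$ of depth $0$} is the slot it uses on side $i$. Its branch on side $i$ of depth $d+1$ consists of this slot and, for each other edge $e'$ at the same vertex, the label of $e'$ and the depth-$d$ branches of $e'$ on the sides other than $i$. The \emph{view of $e$ of shape $\vec d = (d_1, \dots, d_k)$} consists of the label of $e$ and its branch of depth $d_i$ on each side $i$. The view of shape $(t, \dots, t)$ is the labeled ball of radius $2t+1$ around $e$.

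Let $\bT$ be the infinite regular $k$-partite hypergraph whose incidence graph is a tree. By (X2), a labeling of $\bT$ can be built outward from any node, choosing an arbitrary edge of $X$ for each slot that is reached. From now on, a \emph{view} means a view in some labeling of $\bT$. A \emph{star on side $i$} is the set of views, of a common shape, of the $\Delta$ edges at a side-$i$ vertex in some labeling of $\bT$.

\begin{definition}[rules and certificates]
Consider views and stars of shape $(t, \dots, t)$. A \emph{rule} assigns a value $x(\tau) \in \{0,1\}$ to each view $\tau$, with at most one value $1$ in each star. A \emph{$\gamma$-certificate} for $x$ consists of real numbers $f_i(\tau)$ such that
$$
\sum_{i=1}^k f_i(\tau) = -x(\tau) \quad \text{for each view $\tau$}, \qquad \sum_{\tau \in S} f_i(\tau) \leq -\gamma/k \quad \text{for each star $S$ on side $i$}.
$$
\end{definition}

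Summing these conditions shows that the rule selects a matching of density at least $\gamma$ in every finite labeled hypergraph. We need the converse.

\begin{lemma}
\label{dual-lem}
There is an integer $q \leq \exp\exp(\Delta^{O(t)})$ with the following property. If a rule has no $\gamma$-certificate, then it selects a matching of density less than $\gamma$ in some labeled regular $k$-partite hypergraph with at most $q$ nodes.
\end{lemma}
\begin{proof}
Let $\mathcal S_i$ be the set of stars on side $i$. Consider the following linear program, with free variables $\mu(\tau)$ and variables $\nu_i(S) \geq 0$ for $S \in \mathcal S_i$:
$$
\text{minimize } \sum_\tau x(\tau) \mu(\tau) \quad \text{subject to} \quad \sum_{S \in \mathcal S_i : \tau \in S} \nu_i(S) = \mu(\tau) \ \text{ for all } i, \tau, \qquad \sum_{i} \sum_{S \in \mathcal S_i} \nu_i(S) = k.
$$
Its dual asks for the largest $\gamma'$ such that $x$ has a $\gamma'$-certificate. The dual is feasible, since $\gamma'$ may be negative, and by hypothesis its optimum is less than $\gamma$. So the primal has a basic optimal solution of value less than $\gamma$. Summing the constraints over $\tau$ shows that $\sum_S \nu_i(S)$ does not depend on $i$, and hence equals $1$.

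The number of variables is $Q \leq \exp(\Delta^{O(t)})$. By Cramer's rule, we can make the solution integral by multiplying it by a positive integer at most $Q!$. After this scaling, create $\nu_i(S)$ vertices on side $i$ for each $S \in \mathcal S_i$. Give each of them $\Delta$ stubs, marked with the views in $S$. For each $\tau$, every side has $\mu(\tau)$ stubs marked $\tau$. Join these arbitrarily into $\mu(\tau)$ edges, and give these edges the central label of $\tau$. The result is a labeled regular $k$-partite hypergraph with at most $q = (k + \Delta) Q!$ nodes.

We claim that for $d \leq t$ the depth-$d$ branches of every edge agree with those of its mark. This is clear for $d = 0$. A branch of depth $d+1$ is assembled from the labels and depth-$d$ branches of the other edges at one vertex. By induction these agree with their marks. Since the marks at the vertex form a star, they are related by the same recursion, and the claim follows. So the view of each edge is its mark, and the density of the selected matching is the value of the linear program.
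\end{proof}

The labels in this hypergraph may repeat, so we still have to produce distinct identifiers.

\begin{proposition}
\label{reduce-prop}
Suppose that no rule has a $\gamma$-certificate. There is $n_0$ with $\log^* n_0 \leq \log^*(t \Delta) + O(1)$ such that, for $n \geq n_0$, every deterministic matching algorithm of depth $t$ outputs a matching of density less than $\gamma$ on some regular $k$-partite hypergraph.
\end{proposition}
\begin{proof}
Let $C$ be the number of nodes of $\Inc(X)$. Give these nodes disjoint blocks of $N = \lfloor n/C \rfloor$ identifiers each. A \emph{transversal} picks one identifier from each block. It turns every view into a ball with distinct identifiers, and so the algorithm defines a $\{0,1\}$-valued function on views. This function is a rule. Indeed, the ball of radius $2t+2$ around a vertex of $\bT$ becomes a valid input, on which the algorithm outputs a matching.

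Let $Q \leq \exp(\Delta^{O(t)})$ bound the number of views. Some rule $x$ arises from at least a $2^{-Q}$ fraction of the transversals. Choose $q$ identifiers independently and uniformly from each block. By Jensen's inequality, applied to one block at a time, all $q^C$ transversals of the chosen identifiers give the rule $x$ with probability at least $2^{-Q q^C}$. Some identifier is chosen twice with probability at most $C q^2 / N$. So if $N > C q^2 2^{Q q^C}$, there are $q$ distinct identifiers in each block such that all their transversals give $x$. This condition holds for all $n \geq n_0$, where $n_0 = \exp\exp\exp(\Delta^{O(t)})$.

Take the hypergraph given by Lemma~\ref{dual-lem} for $x$. Assign its nodes distinct identifiers, each taken from the $q$ identifiers chosen for its label. The labels within a view are distinct, so the identifiers there extend to a transversal of the chosen sets. Hence the algorithm agrees with $x$ on every edge.
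\end{proof}

The argument works within any set of $n_0$ identifiers. By taking disjoint unions, we may therefore assume that the hard instance uses all but at most $n_0$ of the $n$ identifiers.

\section{Round elimination with prices}
\label{elim-sec}
It remains to show that rules of small depth do not have good certificates.

\begin{definition}[price systems]
A \emph{price function} is a bounded non-decreasing function $g : \bR \to \bR$; we denote its limits by $g(\pm \infty)$. A \emph{price system of shape $\vec d$} assigns a tuple $(g_1^\tau, \dots, g_k^\tau)$ of price functions to each view $\tau$ of shape $\vec d$. It has \emph{budgets} $B_1, \dots, B_k$ if
$$
\sum_{\tau \in S} g_i^\tau(y) \leq B_i(y) \qquad \text{for each star $S$ on side $i$ and each $y \in \bR$.}
$$
\end{definition}

Given a rule $x$, a $\gamma$-certificate $f$ and a price function $\phi \geq 0$, we get a price system of shape $(t, \dots, t)$ and its budgets by setting
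\begin{equation}
\label{init}
g_i^\tau(y) = f_i(\tau) + x(\tau) \phi(y), \qquad B_i(y) = \phi(y) - \gamma/k.
\end{equation}

We will use two linear operations on price functions. One replaces $g(y)$ by $\bE[g(y + \xi)]$ for a random variable $\xi$. The other replaces $g(y)$ by $g(y) + \zeta g(\infty)$ for some $\zeta \geq 0$. If we apply one of these to all the functions on side $i$ and also to $B_i$, then the budgets remain valid. Our third operation shortens the views.

\begin{lemma}
\label{elim-lem}
Consider a price system of shape $\vec d$, and a side $j$ with $d_j = \max_i d_i \geq 1$. Let $\vec d'$ be obtained by decreasing $d_j$ by one. For a view $\tau$ of shape $\vec d'$, define
$$
g_j^\tau(y) = \min_\omega g_j^\omega(y), \qquad g_i^\tau(y) = \max_\omega g_i^\omega(y) \quad \text{for } i \neq j,
$$
where $\omega$ ranges over the finitely many views of shape $\vec d$ which extend $\tau$. This is a price system of shape $\vec d'$ with the same budgets.
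\end{lemma}
\begin{proof}
Take a star of shape $\vec d'$ at a vertex $v$ in a labeling of $\bT$, and fix $y$. If $v$ is on side $j$, then each minimum is at most the value for the actual view of shape $\vec d$ in this labeling, so the budget holds.

Suppose $v$ is on side $i \neq j$. For each edge $e$ at $v$, relabel its branch on side $j$ beyond depth $d_j - 1$, so that the view of $e$ becomes the extension maximizing $g_i^\omega(y)$. These changes are made in disjoint parts of $\bT$. The other edges at $v$ see this branch of $e$ only to depth $d_i - 1 \leq d_j - 1$, or not at all if $d_i = 0$, so their views are not affected. Thus the maximizing extensions form a star of shape $\vec d$, and the budget holds.
\end{proof}

We call this operation \emph{elimination on side $j$}. The next definition gives the condition on edges which we want to have at the end of the eliminations.

\begin{definition}[height and loss]
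The \emph{height} of a tuple $(g_1, \dots, g_k)$ is $R = \sum_i g_i(\infty)$. The tuple has \emph{loss $\Lambda$} if, for all $y \in \bR^k$,
$$
\sum_i g_i(y_i) < 0 \quad \Longrightarrow \quad R \geq e^{y_1 + \dots + y_k - \Lambda}.
$$
\end{definition}

\begin{lemma}
\label{zero-lem}
Let $\Delta > 36^4$. Consider a price system of shape $(0, \dots, 0)$ with budgets $B_i \leq 3$, in which every tuple has loss $\Lambda$. If $y_1 + \dots + y_k \geq \Lambda - \ell/2$, then
$$
\sum_i B_i(y_i) \geq -27 \Delta^{-1/4}.
$$
\end{lemma}
\begin{proof}
First note that every tuple satisfies
\begin{equation}
\label{infty}
g_i(y_i) + \sum_{j \neq i} g_j(\infty) \geq 0.
\end{equation}
Otherwise we could apply the loss condition with the other prices arbitrarily large, and $R$ would be infinite.

A view is now an edge of $X$, and a star is an arbitrary choice of one edge for each slot of a vertex. For a slot $s$ on side $i$, let $g_s$ be the pointwise maximum of $g_i^\tau$ over the edges $\tau$ using $s$. Then the functions $g_s$ for the $\Delta$ slots of a side-$i$ vertex sum to at most $B_i$. In particular, every vertex has a slot with $g_s(\infty) \leq 3/\Delta$.

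Call a side-$i$ vertex \emph{typical} if all its slots have $g_s(y_i) \geq -6/\Delta$. At least half the vertices on each side $i$ are typical. If not, mark the slots with $g_s(y_i) < -6/\Delta$ on side $i$, and the slots with $g_s(\infty) \leq 3/\Delta$ on the other sides. The edge given by (X3) would contradict Eq.~(\ref{infty}).

Let $\delta = \Delta^{-1/4}$. By averaging, each typical vertex on side $i$ has a slot $s$ with
$$
g_s(y_i) + \delta g_s(\infty) \leq (B_i(y_i) + 3 \delta)/\Delta.
$$
Since $g_s(\infty) \geq g_s(y_i) \geq -6/\Delta$, this slot satisfies
$$
g_s(\infty) \leq \frac{12}{\delta \Delta}, \qquad g_s(y_i) \leq \frac{B_i(y_i) + 9 \delta}{\Delta}.
$$
By (X3), some edge uses such a slot on every side. Its tuple has height at most $36 \Delta^{-3/4} < \Delta^{-1/2} \leq e^{y_1 + \dots + y_k - \Lambda}$. The loss condition gives $0 \leq \sum_i g_i(y_i) \leq \frac{1}{\Delta} \sum_i (B_i(y_i) + 9 \delta)$.
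\end{proof}

\section{Hypergraphs of rank three}
\label{rank3-sec}
We now take $k = 3$ and prove the following bound.

\begin{theorem}
\label{rank3-thm}
Let $\Delta > 36^4$ and $T \geq 1$. There is $n_0$ with $\log^* n_0 \leq \log^*(T \Delta) + O(1)$ such that, for $n \geq n_0$, every deterministic $T$-round matching algorithm outputs a matching of density less than
$$
34 \exp \Bigl( - \frac{\ell^2}{200 (T + \ell)} \Bigr)
$$
on some regular $3$-partite hypergraph.
\end{theorem}

Let $\xi$ be an exponential random variable with mean one, and define
$$
K^+ g(y) = \bE[ g(y + \xi) ], \qquad K^- g(y) = \bE[ g(y - \xi) ].
$$
For any price function $g$, the function $K^+ g$ is a concave function of $e^y$. Indeed, $K^+$ maps the step function $[[y \geq y_0]]$ to $\min(1, e^{y - y_0})$, and outside a countable set $g$ is a constant plus a non-negative mixture of step functions.

\begin{definition}[good triples]
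A triple $(g_1, g_2, g_3)$ is \emph{$3$-good} if, for all $y_1, y_2 \in \bR$,
$$
\sup_{y_3} \Bigl( g_1(y_1) + g_2(y_2) + K^+ g_3(y_3) - e^{y_1 + y_2 + y_3} \Bigr) \geq 0.
$$
We define \emph{$1$-good} in the same way, with the roles of sides $1$ and $3$ exchanged. A price system is \emph{$i$-good} if all its triples are.
\end{definition}

\begin{proposition}
\label{good-elim}
Elimination on a side $j \neq i$ turns an $i$-good price system into an $i$-good price system.
\end{proposition}
\begin{proof}
Fix a shortened view and the two prices other than $y_i$. Choose the extension $\omega$ which minimizes $g_j^\omega(y_j)$. On the other two sides, the new functions are pointwise at least those of $\omega$. So the supremum for the new triple is at least the supremum for $\omega$.
\end{proof}

In order to eliminate on every side, we must be able to change the distinguished side. This is the step which requires rank three.

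\begin{lemma}
\label{switch-lem}
If $(g_1, g_2, g_3)$ is $3$-good, then $(g_1, K^- g_2, K^+ g_3)$ is $1$-good. Likewise, if $(g_1, g_2, g_3)$ is $1$-good, then $(K^+ g_1, K^- g_2, g_3)$ is $3$-good.
\end{lemma}
\begin{proof}
By symmetry it suffices to prove the first statement. Let $G = K^+ g_3$ and $F(u) = \sup_y ( G(y) - e^{u + y} )$. The hypothesis says that $g_1(y_1) + g_2(y_2) + F(y_1 + y_2) \geq 0$ for all $y_1, y_2$. Apply it at the point $(y_1 + \xi, y_2 - \xi)$ and take expectations. The argument of $F$ does not change, so
\begin{equation}
\label{sw1}
K^+ g_1(y_1) + K^- g_2(y_2) + F(y_1 + y_2) \geq 0.
\end{equation}
Now fix $y_2$ and $y_3$. We must show that
\begin{equation}
\label{sw2}
\sup_{y_1} \Bigl( K^+ g_1(y_1) + K^- g_2(y_2) + G(y_3) - e^{y_1 + y_2 + y_3} \Bigr) \geq 0.
\end{equation}
As $G$ is non-decreasing and concave in $e^y$, there is $p \geq 0$ with $G(y) \leq G(y_3) + p (e^y - e^{y_3})$ for all $y$. If $p > 0$, choose $y_1$ with $e^{y_1 + y_2} = p$. Then $F(y_1 + y_2) = G(y_3) - e^{y_1 + y_2 + y_3}$, and Eq.~(\ref{sw1}) gives Eq.~(\ref{sw2}). If $p = 0$, then $F \leq G(y_3)$ everywhere, and Eq.~(\ref{sw2}) follows from Eq.~(\ref{sw1}) by letting $y_1 \to -\infty$.
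\end{proof}

\begin{proof}[Proof of Theorem~\ref{rank3-thm}]
Let $t = T+1$, and suppose a rule $x$ has a $\gamma$-certificate with $\gamma \geq 0$. Form the price system of Eq.~(\ref{init}) with $\phi(y) = 2 [[y \geq 0]]$. Its triples satisfy
$$
\sum_i g_i(y_i) = x(\tau) \bigl( \phi(y_1) + \phi(y_2) + \phi(y_3) - 1 \bigr).
$$
We check that they are $3$-good, using $K^+ g_3 \geq g_3$. If $x(\tau) = 0$ or $\max(y_1, y_2) \geq 0$, let $y_3 \to -\infty$. Otherwise take $y_3 = 0$, which gives at least $1 - e^{y_1 + y_2} \geq 0$.

Repeat the following $t$ times. Eliminate on sides $1$ and $2$; make the system $1$-good by Lemma~\ref{switch-lem}; eliminate on side $3$; and make the system $3$-good again by Lemma~\ref{switch-lem}. Each repetition changes the shape from $(d,d,d)$ to $(d-1,d-1,d-1)$. By Proposition~\ref{good-elim}, we end with a $3$-good system of shape $(0,0,0)$. Apply $K^+$ once more on side $3$, so that every triple satisfies
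$$
\sup_{y} \Bigl( g_1(y_1) + g_2(y_2) + g_3(y) - e^{y_1 + y_2 + y} \Bigr) \geq 0 \qquad \text{for all } y_1, y_2.
$$
Such a triple has loss $0$. For if $\sum_i g_i(y_i) < 0$, then the supremum over $y \leq y_3$ is negative, while the supremum over $y > y_3$ is at most $R - e^{y_1 + y_2 + y_3}$.

In total we have applied $K^+$ on side $1$ exactly $t$ times, $K^-$ on side $2$ exactly $2t$ times, and $K^+$ on side $3$ exactly $t+1$ times. Let $\Gamma_s$ denote a sum of $s$ independent copies of $\xi$. The final budgets are
$$
B_1(y) = 2 \Pr( \Gamma_t \geq -y) - \tfrac{\gamma}{3}, \quad B_2(y) = 2 \Pr(\Gamma_{2t} \leq y) - \tfrac{\gamma}{3}, \quad B_3(y) = 2 \Pr(\Gamma_{t+1} \geq -y) - \tfrac{\gamma}{3}.
$$
Set $z = \ell/7$ and $(y_1, y_2, y_3) = (-t-z, \ 2t - z, \ -t-1-z)$. These prices sum to $-1 - 3\ell/7 \geq -\ell/2$, since $\ell > 14$. By the Chernoff bound, each of the events $\Gamma_s \geq s + z$ and $\Gamma_s \leq s - z$ has probability at most $\exp(-\frac{z^2}{2(s+z)})$. For $s \leq 2t$, this is at most
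$$
\beta = \exp \Bigl( - \frac{\ell^2}{196 t + 14 \ell} \Bigr).
$$
Lemma~\ref{zero-lem} now gives $\gamma \leq 6 \beta + 27 \Delta^{-1/4} \leq 33 \beta$. So no rule has a $34\beta$-certificate. The theorem follows from Proposition~\ref{reduce-prop}, as $196 t + 14 \ell \leq 200 (T + \ell)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-is}]
Let $\Delta' = \lfloor \Delta/3 \rfloor$. A rank-$3$ hypergraph of maximum degree $\Delta'$ has a line graph of maximum degree at most $\Delta$, and one round on the line graph takes two rounds on the hypergraph. Running the independent set algorithm there gives matchings of density at least $\frac{\Delta'}{\rho \Delta} = \Omega(1)$ in all regular $3$-partite hypergraphs of degree $\Delta'$. Now apply Theorem~\ref{rank3-thm}.
\end{proof}

\section{Hypergraphs of arbitrary rank}
\label{rank-sec}
We first describe the algorithm. Discard the edges of weight zero. Let $N[e]$ be the set of edges which meet $e$, including $e$ itself, so $|N[e]| \leq r \Delta$. Put $w_{ef} = \min(a(e), a(f))$ for $f \in N[e]$, and $w_{ef} = 0$ otherwise. Following \cite{fggkr}, we measure a vector $x \in [0,1]^E$ by
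$$
U(x) = \sum_e a(e) x_e, \qquad Q(x) = \sum_{\{e,f\} : e \neq f} w_{ef} x_e x_f.
$$
If $x$ is integral, then discarding the lighter edge of each intersecting pair (breaking ties by identifier) leaves a matching of weight at least $U(x) - Q(x)$.

Our starting vector comes from a weighted form of the doubling procedure of \cite{fgk}. It avoids both a general linear programming solver and any dependence on the range of the weights.

\begin{lemma}
\label{start-lem}
In $O(\log(r\Delta))$ rounds we can find $x \in [0,1]^E$, whose entries are powers of two greater than $\frac{1}{8 r \Delta}$, such that $U(x) \geq \frac{a^*(H)}{8r}$ and $Q(x) \leq U(x)/4$.
\end{lemma}
\begin{proof}
Define the load of $e$ to be $\sum_{f \in N[e]} w_{ef} x_f$. Initially all entries equal the power of two in $(\frac{1}{8 r \Delta}, \frac{1}{4 r \Delta}]$. In each step, every edge $e$ with load less than $a(e)/8$ doubles $x_e$. Loads never decrease, so an edge which stops doubling never resumes. The load of $e$ is at least $a(e) x_e$, so the entries stay below $1$ and the process ends after $O(\log (r\Delta))$ steps.

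At the end, every edge $e$ has load at least $a(e)/8$. So every fractional matching $h$ satisfies
$$
\sum_e a(e) h(e) \leq 8 \sum_f a(f) x_f \sum_{e \in N[f]} h(e) \leq 8 r U(x).
$$
Just after the last doubling of $e$ (or at the start, if there is none), its load is at most $a(e)/4$. At that time, all edges which stop no later than $e$ have their final values. Charging each pair to the edge which stops later gives $Q(x) \leq \sum_e x_e a(e)/4$.
\end{proof}

For rounding we use the following result of Ghaffari and Kuhn; see also \cite{fggkr}.

\begin{lemma}[\cite{gk}]
\label{gk-lem}
Consider a graph of maximum degree at most $d$, with non-negative edge weights and a proper $O(d^2)$-coloring. For $\delta \in (0,1]$, a deterministic $O(1/\delta + \log^* d)$-round algorithm colors the vertices with $O(1/\delta)$ colors so that the monochromatic edges carry at most a $\delta$ fraction of the total weight.
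\end{lemma}

\begin{lemma}
\label{round-lem}
Suppose the line graph of $H$ has a given proper $O(r^2 \Delta^2)$-coloring. Let $\beta > 0$ and $\delta \in (0,1]$, and let $p \leq 1/2$ be a power of two. Suppose that the non-zero entries of $x$ are powers of two in $[p,1]$. In $O(1/\delta + \log^*(r\Delta))$ rounds we can find $x'$, whose non-zero entries are powers of two in $[2p,1]$, with
$$
U(x') - \beta Q(x') \geq U(x) - \beta (1 + \delta) Q(x).
$$
\end{lemma}
\begin{proof}
Let $F = \{ e : x_e = p \}$. We set $x'_e = p(1 + s_e)$ for $e \in F$, with signs $s_e = \pm 1$, and we keep the other entries. Then $U - \beta Q$ changes by
$$
\sum_{e \in F} c_e s_e - \beta p^2 \sum_{\{e,f\} \subseteq F, \, e \neq f} w_{ef} s_e s_f, \qquad \text{where } c_e = p \Bigl( a(e) - \beta \sum_{f \neq e} w_{ef} x_f \Bigr).
$$
Apply Lemma~\ref{gk-lem} to the line graph of $F$ with weights $w_{ef}$, and process the colors in order. Each edge $e$ chooses its sign so that $s_e ( c_e - \beta p^2 \sum_f w_{ef} s_f ) \geq 0$, where the sum is over the edges $f \in F$ of earlier colors. The only terms not accounted for come from monochromatic pairs. Their total absolute value is at most $\beta \delta Q(x)$.
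\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
(1) Color the line graph with $O(r^2 \Delta^2)$ colors in $O(\log^* n)$ rounds \cite{lin92}. Let $x$ be given by Lemma~\ref{start-lem}, and let $b$ be the largest power of two with $b \leq \rho/16$. The entries of $x/b$ are at least $2^{-L}$, where $L = \lceil \log_2 (8 b r \Delta) \rceil = O(\log (r \Delta))$. Set $\delta = \ln(2b)/L$, so that $(1+\delta)^L \leq 2b$. Starting from $x/b$, apply Lemma~\ref{round-lem} $L$ times, with $\beta = (1+\delta)^{L-1}, \dots, (1+\delta)^0$ in turn. We obtain an integral vector, and hence a matching $M$, with
$$
a(M) \geq U(x/b) - 2b \, Q(x/b) = \frac{U(x) - 2 Q(x)}{b} \geq \frac{U(x)}{2b} \geq \frac{a^*(H)}{\rho r}.
$$
The rounding takes $O(L/\delta + L \log^*(r \Delta))$ rounds. Since $\ln (2b) = \Omega(\log \rho)$, this gives the stated complexity.

(2) Let $s = \lfloor r/3 \rfloor + 1 \geq 2$ and $\Delta' = s \lfloor \Delta/2 \rfloor \geq r \Delta/9$. Given a hypergraph $H'$ of rank $3$ and maximum degree $\Delta'$, we form a hypergraph $H$ with the same edge set $E$ as follows. Each vertex of $H'$ splits its edges into $s$ groups of size at most $\lfloor \Delta/2 \rfloor$. It is replaced by one new vertex for each pair of groups, which belongs to the edges of those two groups. Then $H$ has rank at most $3(s-1) \leq r$ and maximum degree at most $\Delta$. Two edges meet in $H$ exactly when they meet in $H'$. With unit weights, $a^*(H) \geq |E|/\Delta$.

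A $T$-round algorithm on $H$ can be simulated on $H'$ in $T + O(1)$ rounds, and the range of identifiers grows by a factor of at most $s^2$. If $H'$ is regular and $3$-partite of degree $\Delta'$, the resulting matching has density at least $\frac{\Delta'}{\rho r \Delta} \geq \frac{1}{9 \rho}$. When $c$ is small, the assumption $2 \leq (r\Delta)^c$ ensures that $\Delta' > 36^4$. We may assume $T \leq \log^2(r \Delta)$, so that Theorem~\ref{rank3-thm} applies with $\log^* n_0 \leq \log^*(r\Delta) + O(1)$. It gives
$$
T + O(1) + \ln \Delta' \geq \frac{\ln^2 \Delta'}{200 \ln(306 \rho)}.
$$
For $2 \leq \rho \leq (r\Delta)^c$ and $c$ small enough, this implies $T = \Omega(\log^2(r \Delta) / \log \rho)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
The algorithm is Theorem~\ref{main2}(1) with $\rho = 16$. A $\rho$-approximation has density at least $\frac{1}{3 \rho}$ in a regular $3$-partite hypergraph. For fixed $\rho$ and large $\Delta$, Theorem~\ref{rank3-thm} rules this out for some $T = \Theta(\log^2 \Delta)$ and some $n$ with $\log^* n \leq \log^* \Delta + O(1)$.
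\end{proof}

\section{Maximum matching in graphs}
\label{graph-sec}
We now take $k = 2$. The construction depends on an integer $m \geq 2$ and a real number $\zeta \in (0,1)$, which we choose later. Define
\begin{align*}
J &= \lceil 2 \log_2 (1/\zeta) \rceil, & P &= \ln ( 2^{12J + 1} / \zeta^3 ), & \eta &= 2^{15 - m} m, \\
\sigma_j &= 2^{34 + j} m P, & p_j &= p_0 \, 2^{-j} \min(1, 4^{m-j}), & \theta_j &= p_j/64,
\end{align*}
where $j$ ranges over the non-negative integers and $p_0 \in [\frac12, 1]$ is chosen so that $\sum_j p_j = 1$. Note that $p_j/8 \leq p_{j+1} \leq p_j/2$.

Let $K_j g(y)$ be the average of $g$ over $[y - \sigma_j, y + \sigma_j]$, and let $K = \sum_j p_j K_j$. Thus $K g(y) = \bE[g(y + \xi)]$, where $\xi$ is now a symmetric random variable which is uniform on $[-\sigma_j, \sigma_j]$ with probability $p_j$. Summing the series gives
\begin{equation}
\label{moments}
\bE |\xi| \leq m \sigma_0, \qquad \bE[\xi^2] \leq 2^m \sigma_0^2.
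\end{equation}

For a pair $(g_1, g_2)$ of price functions, a real number $\Lambda$ and a point $y = (y_1, y_2)$, define
\begin{align*}
v(y) &= -g_1(y_1) - g_2(y_2), & Z_j(y) &= \frac{1}{\sigma_j} \int_0^{\sigma_j} v(y_1 - u, y_2 - u) \, du, \\
\lambda_j(y) &= 2^{12(J - j)} e^{y_1 + y_2 - \Lambda}, & \Phi(y) &= \max_{0 \leq j \leq J} \theta_j \bigl( Z_j(y) - \lambda_j(y) \bigr)_+.
\end{align*}

\begin{definition}[tame pairs]
A pair $(g_1, g_2)$ of height $R$ is \emph{$(\Lambda, \kappa)$-tame} if:
\begin{enumerate}
\item[(T1)] $R \geq 0$, and both $g_1(\infty) + g_2(-\infty)$ and $g_1(-\infty) + g_2(\infty)$ are at least $\zeta R/2$.
\item[(T2)] $v(y) \leq \kappa \Phi(y)$ for every $y$ with $\zeta^2 R \leq \lambda_0(y)$.
\end{enumerate}
\end{definition}

Let us explain these conditions. The loss condition says that if $v(y)$ is positive, then the pair has large height. Condition (T2) is a quantitative version of this: if $v(y)$ is positive, then $v$ is much larger at somewhat lower prices, on one of the scales $\sigma_j$. Condition (T1) will prevent an elimination step from lowering the height by more than a factor of $2/\zeta$, in the cases that matter.

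\begin{proposition}
\label{tame-prop}
A $(\Lambda, \kappa)$-tame pair has $v(y) \leq 0$ whenever $R \leq e^{y_1 + y_2 - \Lambda}$. Consequently it has loss $\Lambda$, and it is $(\Lambda + P, 1)$-tame.
\end{proposition}
\begin{proof}
By (T1), we have $v \leq -g_1(-\infty) - g_2(-\infty) \leq R$ everywhere. If $R \leq e^{y_1 + y_2 - \Lambda} = \lambda_J(y)$, then $Z_j(y) \leq R \leq \lambda_j(y)$ for all $j \leq J$. So $\Phi(y) = 0$, and (T2) gives $v(y) \leq 0$.

When $\Lambda$ is replaced by $\Lambda + P$, condition (T2) concerns only points with $\zeta^2 R \leq \frac12 \zeta^3 e^{y_1 + y_2 - \Lambda}$. We have just seen that $v(y) \leq 0$ at such points.
\end{proof}

The following lemma takes the place of Proposition~\ref{good-elim} and Lemma~\ref{switch-lem}. We prove it in Section~\ref{step-sec}. By symmetry, it also holds with the two sides exchanged.

\begin{lemma}
\label{step-lem}
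Let $\kappa \geq 1$ and $\kappa' = (1 + \eta) \kappa \leq 2$. Given a finite non-empty family of $(\Lambda, \kappa)$-tame pairs $(g_1^\omega, g_2^\omega)$, define
$$
\hat g_1 = K \bigl( \max_\omega g_1^\omega \bigr), \qquad \hat g_2 = \min_\omega \bigl( K g_2^\omega \bigr), \qquad g_i' = \hat g_i + \zeta \hat g_i(\infty).
$$
Then $(g_1', g_2')$ is $(\Lambda, \kappa')$-tame.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{main3}]
For part (1), set $\epsilon = 1$. Let $c \in (0, \frac18)$ be a small constant, depending on $\rho$ in part (1), and let $\Delta$ be large in terms of $c$. Define
$$
\mathcal L = \ln(\ell/\epsilon), \qquad t = \Bigl\lceil \frac{c \, \ell^{3/2}}{\epsilon \mathcal L^3} \Bigr\rceil, \qquad m = \Bigl\lceil \log_2 \frac{\sqrt \ell}{\epsilon \mathcal L} \Bigr\rceil, \qquad \zeta = \frac{\epsilon}{t \ell}.
$$
Both $t$ and $m$ tend to infinity with $\Delta$, uniformly in $\epsilon$, so we may assume $\eta \leq 1/2$. With absolute implied constants, we have $m, P = O(\mathcal L)$, $\sigma_0 = O(\mathcal L^2)$ and $\eta = O(\epsilon \mathcal L^2 / \sqrt \ell)$. Also $\mathcal L = O(c \ell)$, because $\epsilon \geq \Delta^{-c}$.

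Suppose a rule $x$ of depth $t$ has a $\gamma$-certificate with $\gamma \geq 0$. Form the price system of Eq.~(\ref{init}) with $\phi(y) = [[y \geq 0]]$, and replace each function $g$ by $g + \zeta g(\infty)$. The pair at a view $\tau$ then has
$$
R = (1 + \zeta) x(\tau), \qquad v(y) = x(\tau) \bigl( 1 - \zeta - [[y_1 \geq 0]] - [[y_2 \geq 0]] \bigr).
$$
This pair is $(P,1)$-tame. Indeed, both sums in (T1) equal $\zeta x(\tau)$. If $x(\tau) = 0$ then $v = 0$. If $x(\tau) = 1$, then (T2) concerns only points with $y_1 + y_2 > 0$, where $v \leq 0$.

Now eliminate $2t$ times, alternating between the sides. In each step we apply $K$ on the minimizing side before the elimination and on the maximizing side after it. We then replace each function $g$ by $g + \zeta g(\infty)$. By Lemma~\ref{step-lem}, a step multiplies $\kappa$ by $1 + \eta$. After every $\lfloor \ln 2 / \eta \rfloor \geq \frac{1}{3 \eta}$ steps we use Proposition~\ref{tame-prop} to reset $\kappa$ to $1$, so that it never exceeds $2$. We end with a system of shape $(0,0)$ whose pairs have loss
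$$
\Lambda \leq (1 + 6 \eta t) P = O(c \ell).
$$
For small $c$, this is at most $\ell/4$.

Let $Y$ be a sum of $2t$ independent copies of $\xi$. By Eq.~(\ref{moments}), $\bE[Y^2] \leq 2^{m+1} t \sigma_0^2 = O(c \ell^2/\epsilon^2)$. The terms $\zeta g(\infty)$ raise the budgets by at most $(1 + \zeta)^{2t+1} - 1 \leq 6 t \zeta$ in total. So the final budgets satisfy
$$
B_i(y) \leq \Pr(Y \geq -y) - \gamma/2 + 6 \epsilon/\ell \leq 3.
$$
For any real $z$, apply Lemma~\ref{zero-lem} with $(y_1, y_2) = (-z - \ell/4, z)$. As $Y$ is symmetric and has no atoms, we get
\begin{equation}
\label{final}
\gamma \leq 1 - \Pr \bigl( z \leq Y \leq z + \ell/4 \bigr) + 12 \epsilon/\ell + 27 \Delta^{-1/4}.
\end{equation}
The last two terms are $o(\epsilon)$.

For part (1), take $z = -\ell/8$. Chebyshev's inequality gives $\gamma \leq O(c) + o(1)$, which is less than $1/\rho$ for small $c$.

For part (2), Chebyshev's inequality shows that $|Y| \leq \frac{\ell}{32 \epsilon}$ with probability at least $3/4$ for small $c$. This range is covered by $\lceil \frac{1}{4 \epsilon} \rceil \leq \frac{1}{2 \epsilon}$ intervals of length $\ell/4$. One of them contains $Y$ with probability at least $3 \epsilon/2$, and then Eq.~(\ref{final}) gives $\gamma < 1 - \epsilon < \frac{1}{1 + \epsilon}$.

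Regular bipartite graphs have perfect matchings. So in both cases, Proposition~\ref{reduce-prop} shows that no algorithm of depth $t$ achieves the required ratio.
\end{proof}

\section{Proof of Lemma~\ref{step-lem}}
\label{step-sec}
We first show that averaging by $K$ nearly preserves an inequality of the form (T2). We then account for the maximum and the minimum.

For price functions $\varphi \leq \psi$, define
$$
w = \psi - \varphi, \qquad z_j(s) = \frac{1}{\sigma_j} \int_0^{\sigma_j} \bigl( \psi(s + u) - \varphi(s - u) \bigr) \, du.
$$
The integrand is non-negative.

\begin{proposition}
\label{smooth-prop}
Let $\alpha > 0$, $\kappa \geq 1$ and $\lambda_j = 2^{-12 j} \lambda_0 > 0$. Suppose that:
\begin{enumerate}
\item[(a)] $\psi(s - P) \leq \varphi(s) \leq \psi(s)$ for all $s$.
\item[(b)] $K z_j(0) \leq \lambda_j + \alpha/\theta_j$ for all $j \geq 0$.
\item[(c)] Either $\theta_0 \lambda_0 \leq \alpha$, or $w(s) \leq \kappa \sup_j \theta_j (z_j(s) - \lambda_j)_+$ for all $s$.
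\end{enumerate}
Then $K w(0) < (1 + \eta) \kappa \alpha$.
\end{proposition}
\begin{proof}
Let $D(u) = \psi(u) - \varphi(-u)$, which is non-decreasing. Let $h \geq 0$ be the least integer with $\theta_h \lambda_h \leq \alpha$. Then (b) gives $K z_j(0) \leq 2 \alpha/\theta_j$ for all $j \geq h$.

For $|s| \leq \sigma_0$ and $u \geq \sigma_{j+1}$, we have $\psi(s+u) - \varphi(s-u) \geq D(\sigma_j)$. Since $p_0 \geq 1/2$, it follows that $K z_{j+2}(0) \geq D(\sigma_j)/4$. As $\theta_{j+2} \geq \theta_j/64$, we obtain
\begin{equation}
\label{D-bound}
D(\sigma_j) \leq 2^9 \alpha/\theta_j \qquad \text{for } j \geq h.
\end{equation}
We now estimate the terms of $K w(0) = \sum_i p_i K_i w(0)$ in two ways.

\smallskip
\noindent \textbf{Long steps.} In the integral of $\psi - \varphi$ over $[-\sigma_i, \sigma_i]$, use $\varphi(s) \geq \psi(s - P)$ for $s \geq -\sigma_i + P$. Most of the integral cancels, and we get
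\begin{equation}
\label{long1}
K_i w(0) \leq \frac{1}{2 \sigma_i} \Bigl( \int_{\sigma_i - P}^{\sigma_i} \psi - \int_{-\sigma_i}^{-\sigma_i + P} \varphi \Bigr) \leq \frac{P D(\sigma_i)}{2 \sigma_i} = \frac{D(\sigma_i)}{2^{35 + i} m}.
\end{equation}
Together with Eq.~(\ref{D-bound}), this gives
\begin{equation}
\label{long2}
\sum_{i \geq h} p_i K_i w(0) \leq \sum_{i \geq h} 2^{-20-i} \alpha \leq 2^{-h-2} \alpha.
\end{equation}
If $h = 0$ we are done. So assume $h \geq 1$, in which case the second alternative in (c) holds.

\smallskip
\noindent \textbf{Short steps.} Let $|s| \leq \sigma_{h-1}$. For $j \leq h-2$, Eq.~(\ref{D-bound}) and the minimality of $h$ give
$$
z_j(s) \leq D(\sigma_h) \leq 2^{12} \alpha/\theta_{h-1} < 2^{12} \lambda_{h-1} \leq \lambda_j.
$$
So these indices contribute nothing in (c).

Next let $j \geq h-1$. For any $s'$, put $\delta = |s - s'|$. The integrand of $z_j(s)$ at $u$ is at most the integrand of $z_j(s')$ at $u + \delta$, and it is also at most $D(\sigma_{j+1})$. Use the first bound for $u \leq \sigma_j - \delta$ and the second for the remaining $u$. This shows that $z_j(s) \leq z_j(s') + \delta D(\sigma_{j+1})/\sigma_j$. Now take $s' = \xi$ and average. By (b) and Eqs.~(\ref{moments}) and (\ref{D-bound}),
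$$
z_j(s) \leq \lambda_j + \frac{\alpha}{\theta_j} + \frac{|s| + m \sigma_0}{\sigma_{h-1}} \cdot \frac{2^{12} \alpha}{\theta_j}.
$$
Hence (c) gives $w(s) \leq \kappa \alpha \bigl( 1 + 2^{13} (|s| + m \sigma_0)/\sigma_h \bigr)$ for $|s| \leq \sigma_{h-1}$. Using Eq.~(\ref{moments}) again, we see that any set $I \subseteq \{0, \dots, h-1\}$ satisfies
\begin{equation}
\label{short}
\sum_{i \in I} p_i K_i w(0) \leq \kappa \alpha \Bigl( \sum_{i \in I} p_i + 2^{14 - h} m \Bigr).
\end{equation}

\smallskip
\noindent \textbf{Case I: $h \geq m$.} Adding Eq.~(\ref{long2}) to Eq.~(\ref{short}) with $I = \{0, \dots, h-1\}$ gives $K w(0) < \kappa \alpha (1 + 2^{15-h} m) \leq (1 + \eta) \kappa \alpha$.

\smallskip
\noindent \textbf{Case II: $h < m$.} Here $\theta_h \geq 2^{-h-7}$, so $D(\sigma_h) \leq 2^{16+h} \alpha$. By Eq.~(\ref{long1}), we have $K_i w(0) \leq \alpha/2$ for every $i < h$ with $2^{h-i} \leq 2^{18} m$. If this covers all $i < h$, then Eq.~(\ref{long2}) gives $K w(0) < \alpha$.

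Otherwise, choose $i \geq 0$ with $2^{17} m < 2^{h-i} \leq 2^{18} m$. Then $p_i \geq 2^{-i-1} > 2^{16-h} m$. Use the bound $\alpha/2$ for this index, Eq.~(\ref{short}) for the other indices below $h$, and Eq.~(\ref{long2}) for the rest. We get
\[
K w(0) < \kappa \alpha \bigl( 1 - p_i/2 + 2^{15-h} m \bigr) < \kappa \alpha. \qedhere
\]
\end{proof}

\begin{proposition}
\label{dom-prop}
Every bounded measurable function $\pi \geq 0$ satisfies $K_j K \pi \leq \frac{16}{p_j} K \pi$.
\end{proposition}
\begin{proof}
Let $i' = \max(i,j)$. The kernel of $K_j K_i$ is supported on $[-\sigma_{i'+1}, \sigma_{i'+1}]$ and has density at most $\frac{1}{2 \sigma_{i'}}$. Hence $K_j K_i \pi \leq 2 K_{i'+1} \pi$. Since $p_{i+1} \geq p_i/8$, we get
\[
K_j K \pi \leq 2 K_{j+1} \pi + 2 \sum_{i > j} p_i K_{i+1} \pi \leq \frac{16}{p_j} \sum_{i \geq j} p_{i+1} K_{i+1} \pi \leq \frac{16}{p_j} K \pi. \qedhere
\]
\end{proof}

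\begin{proof}[Proof of Lemma~\ref{step-lem}]
We mark the quantities $R, v, Z_j, \Phi$ with $\omega$, a hat or a prime, according to the pair they belong to.

The operator $K$ does not change limits at $\pm \infty$. Applying (T1) to the member of the family which minimizes the limit on side $2$, we see that
\begin{equation}
\label{hat-limits}
\hat g_1(\infty) + \hat g_2(-\infty) \geq 0, \qquad \hat g_1(-\infty) + \hat g_2(\infty) \geq 0.
\end{equation}
In particular $\hat R \geq 0$. Passing to $(g_1', g_2')$ adds $\zeta \hat R$ to both sums, and $R' = (1 + \zeta) \hat R \leq 2 \hat R$. This proves (T1).

For (T2), fix $y$ with $\zeta^2 R' \leq \lambda_0(y)$, and write $\lambda_j = \lambda_j(y)$. We have $v' = \hat v - \zeta \hat R$ and $\Phi' \geq \hat \Phi - \zeta \hat R/64$. So it suffices to show that $\hat v(y) \leq \max( \zeta \hat R, \kappa' \hat \Phi(y) )$. Suppose instead that
\begin{equation}
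\label{contra}
\hat v(y) > \zeta \hat R \qquad \text{and} \qquad \hat v(y) > \kappa' \hat \Phi(y).
\end{equation}
Fix $\omega$ with $\hat g_2(y_2) = K g_2^\omega(y_2)$. Since $\hat v(y) > 0$, we have $g_2^\omega(-\infty) < -\hat g_1(-\infty)$. By (T1) and Eq.~(\ref{hat-limits}),
\begin{equation}
\label{height}
\zeta R^\omega/2 \leq g_1^\omega(\infty) + g_2^\omega(-\infty) \leq \hat g_1(\infty) - \hat g_1(-\infty) \leq \hat R.
\end{equation}

We now restrict attention to the line through $y$ on which the sum of the prices is constant. Define
$$
\psi(s) = -g_2^\omega(y_2 - s), \qquad \varphi(s) = \min \bigl( g_1^\omega(y_1 + s), \psi(s) \bigr), \qquad \pi(s) = \max_{\omega'} g_1^{\omega'}(y_1 + s) - \varphi(s).
$$
Then $\varphi \leq \psi$ are price functions and $\pi \geq 0$. Let $\Pi = K \pi(0)$. As $\xi$ is symmetric, $\hat v(y) = K w(0) - \Pi$. Set
$$
\alpha = K w(0)/\kappa' = (\hat v(y) + \Pi)/\kappa'.
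$$
Since $\kappa' \leq 2$, Eqs.~(\ref{contra}) and (\ref{height}) imply
\begin{equation}
\label{alpha}
\alpha \geq \hat \Phi(y) + \Pi/2, \qquad \alpha > \zeta^2 R^\omega/4 \geq 0.
\end{equation}
We claim that the hypotheses of Proposition~\ref{smooth-prop} hold. Its conclusion $K w(0) < \kappa' \alpha$ will then contradict the definition of $\alpha$.

To show (a), note that Eq.~(\ref{height}) and $\hat R \leq R'$ give $R^\omega \leq 2 \lambda_0/\zeta^3 = e^{y_1 + y_2 + P - \Lambda}$. By Proposition~\ref{tame-prop}, $v^\omega(y_1 + s, y_2 - s + P) \leq 0$ for all $s$. This says that $\psi(s - P) \leq g_1^\omega(y_1 + s)$. Also $\psi(s - P) \leq \psi(s)$, so $\psi(s-P) \leq \varphi(s)$.

To show (b), first let $j \leq J$. Since $\hat g_2 \leq K g_2^\omega$, we have
$$
\hat v(y_1 - u, y_2 - u) \geq K \psi(u) - K \varphi(-u) - K \pi(-u).
$$
Average this over $u \in [0, \sigma_j]$. The last term has average at most $2 K_j K \pi(0)$, which is at most $32 \Pi/p_j = \frac{\Pi}{2 \theta_j}$ by Proposition~\ref{dom-prop}. Using the definition of $\hat \Phi$ and Eq.~(\ref{alpha}), we get
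$$
K z_j(0) \leq \hat Z_j(y) + \frac{\Pi}{2 \theta_j} \leq \lambda_j + \frac{\hat \Phi(y) + \Pi/2}{\theta_j} \leq \lambda_j + \frac{\alpha}{\theta_j}.
$$
Now let $j > J$, so that $\theta_j \leq \zeta^2/64$. By (T1), $\psi(\infty) \leq g_1^\omega(\infty)$ and $\varphi(-\infty) \geq -g_2^\omega(\infty)$. Hence $z_j \leq R^\omega \leq 4 \alpha/\zeta^2 \leq \alpha/\theta_j$ everywhere, which gives (b) in this case as well.

To show (c), suppose first that $\zeta^2 R^\omega > \lambda_0$. Then Eq.~(\ref{alpha}) gives $\alpha > \lambda_0/4 \geq \theta_0 \lambda_0$. Otherwise, (T2) applies to the pair $\omega$ at every point $(y_1 + s, y_2 - s)$, and the thresholds there are again $\lambda_j$. At this point we have $(v^\omega)_+ = w(s)$ and $Z_j^\omega \leq z_j(s)$. So the second alternative in (c) holds.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{id-lem}}
\label{id-app}
Let $L = 2048 \Delta^4$ and $N = 2 (3L)^{2t+3}$. Start with $N$ vertices on each side. Add $LN$ independent edges, each of which chooses a uniformly random slot on each side.

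Call a set of slots on one side \emph{large} if it has at least $N/4$ elements. Fix a large set on each side. The number of edges which use only slots from these sets is binomial, with mean at least $LN/(4\Delta)^3 = 32 \Delta N$. By the Chernoff bound, it is below $16 \Delta N$ with probability at most $e^{-4 \Delta N}$. There are at most $2^{3 \Delta N}$ choices for the sets. So with probability more than $1/2$, every choice of large sets has at least $16 \Delta N$ such edges.

A cycle of length $2j$ in the incidence graph is specified by a cyclic sequence of $j$ edges, and by the side on which each consecutive pair meets. Each edge meets its two neighbors on different sides, so these $j$ coincidences are independent and occur together with probability $N^{-j}$. The expected number of cycles of length at most $4t+4$ is thus at most $\sum_{j=2}^{2t+2} (3L)^j \leq N/2$. With probability at least $1/2$, there are at most $N$ of them.

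Fix an outcome with both properties, and delete one edge from each short cycle. Then (X1) holds, and for every choice of large sets some edge uses only slots from these sets.

Finally, as long as some vertex has an unused slot, delete that vertex and its edges. We claim that each side loses fewer than $N/4$ vertices. Otherwise, consider the first time that some side $i$ has lost $N/4$ vertices. The unused slots which caused these deletions form a large set. So do the slots of the surviving vertices on each other side. Hence, before this process began, some edge used only slots from these sets. That edge was still present when its side-$i$ vertex was deleted, which contradicts its slot being unused.

The remaining hypergraph satisfies (X1) and (X2). It has $|X_i|/2 \geq N/4$ on each side, so it satisfies (X3) as well. \qed

\end{document}
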